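\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{An Integral Test for Pathwise Uniqueness in Stochastic Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} Let $\rho$ be a concave modulus of continuity. We show that the stochastic heat equation with multiplicative white noise is pathwise unique for every noise coefficient with modulus $\rho$ if and only if $\int_0^1r^2\rho(r)^{-4}dr=\infty$. For noise with Riesz covariance $|x|^{-\alpha}$, in any dimension, the same is true with the integrand $r^{q-2}\rho(r)^{-q}$, where $q=4/(2-\alpha)$.

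\section{Introduction}

We study real-valued solutions of
\begin{equation}\label{spde}
\frac{\partial X}{\partial t}=\frac12\Delta X+\sigma(t,x,X)\dot W+b(t,x,X),\qquad t\ge0,\ x\in\R^d.
\end{equation}
The Gaussian noise $\dot W$ has covariance $\delta_0(t-s)k(x-y)$, and we treat two cases together:
\begin{itemize}
\item {\it white noise}: $d=1$ and $k=\delta_0$, in which case we set $\alpha=1$;
\item {\it Riesz noise}: $d\ge1$ and $k(x)=|x|^{-\alpha}$ with $0<\alpha<2\wedge d$.
\end{itemize}

For the ordinary equation $dX=\sigma(X)dB$ it is known exactly which moduli of continuity $\rho$ force pathwise uniqueness. The condition $\int_0^1\rho(r)^{-2}dr=\infty$ is sufficient by the theorem of Yamada and Watanabe \cite{YW}. When it fails, $dX=\rho(|X|)dB$ has a nonzero solution starting at $0$ (see \cite{ES}). This paper finds the corresponding test for \eqref{spde}.

Earlier results on this question concern the moduli $\rho(r)=r^\gamma$. For white noise, Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\gamma>3/4$, and Mueller, Mytnik and Perkins \cite{MMP} gave counterexamples for all $\gamma<3/4$. Li, Xiong and Yang \cite{LXY} have recently proved uniqueness at $\gamma=3/4$. For coloured noise, Rippl and Sturm \cite{RS} improved on \cite{MPS} and obtained uniqueness for $\gamma>\frac12+\frac\alpha4$, as conjectured in \cite{MP}. For Riesz noise we know of no earlier result at this exponent and no earlier counterexample below it.

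Call $\rho:\R_+\to\R_+$ a {\it modulus} if it is continuous and concave, $\rho(0)=0$, and $\rho(r)>0$ for $r>0$. A modulus is nondecreasing and subadditive, and $\rho(r)/r$ is nonincreasing. Put
\begin{equation}\label{test}
q=\frac4{2-\alpha},\qquad I(\rho)=\int_0^1\frac{r^{q-2}}{\rho(r)^q}\,dr .
\end{equation}
For white noise $q=4$.

The coefficients $b$ and $\sigma$ are Borel, and our hypotheses on them are as follows. For each $T$ there is a $c_T$ such that
\begin{equation}\label{growth}
|\sigma(t,x,X)|+|b(t,x,X)|\le c_T(1+|X|)\quad\hbox{for }t\le T\hbox{ and all }x,X.
\end{equation}
For each $K$ there is an $L_K$ such that
\begin{equation}\label{modulus}
|\sigma(t,x,X)-\sigma(t,x,X')|\le L_K\,\rho(|X-X'|)\quad\hbox{for }t,|x|,|X|,|X'|\le K.
\end{equation}
Finally, for some modulus $\varpi$ with $\int_0^1dr/\varpi(r)=\infty$,
\begin{equation}\label{drift}
b(t,x,X)-b(t,x,X')\le c_T\,\varpi(X-X')\quad\hbox{for }t\le T,\ x\in\R^d,\ X>X'.
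\end{equation}

Let $p_t$ and $P_t$ be the kernel and semigroup of $\frac12\Delta$. Let $C_{tem}$ be the space of continuous $f$ on $\R^d$ for which $\sup_xe^{-\lambda|x|}|f(x)|<\infty$ for every $\lambda>0$, with the topology given by these norms. The noise is an $(\cF_t)$-martingale measure, and stochastic integrals are those of \cite{Wal,Dal}. A {\it solution} of \eqref{spde} with initial function $X_0\in C_{tem}$ is an adapted process with paths in $C(\R_+,C_{tem})$ such that, a.s.\ for each $(t,x)$,
\[
X(t,x)=P_tX_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\bigl[\sigma(s,y,X(s,y))W(ds,dy)+b(s,y,X(s,y))\,dy\,ds\bigr].
\]
It is {\it stochastically weak} if the filtered space and the noise are constructed along with it. {\it Pathwise uniqueness} means that two solutions with the same noise and the same initial function agree a.s.

\begin{theorem}\label{thm:unique}
Let $\rho$ be a modulus with $I(\rho)=\infty$, and assume \eqref{growth}, \eqref{modulus} and \eqref{drift}. If $X^1,X^2$ solve \eqref{spde} with the same noise and $X^1_0\le X^2_0$, then $X^1\le X^2$ a.s. In particular \eqref{spde} is pathwise unique.
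\end{theorem}

\begin{theorem}\label{thm:nonunique}
Let $\rho$ be a modulus with $I(\rho)<\infty$. Then
\begin{equation}\label{example}
\frac{\partial X}{\partial t}=\frac12\Delta X+\rho(|X|)\dot W,\qquad X_0=0,
\end{equation}
has a stochastically weak solution such that $P(X\not\equiv0)>0$ and $E\int|X(t,x)|dx<\infty$ for all $t$. Since $0$ is also a solution, pathwise uniqueness and uniqueness in law both fail.
\end{theorem}

The coefficient $\rho(|X|)$ satisfies \eqref{growth} and \eqref{modulus}, so the two theorems give the test.

\begin{corollary}\label{cor:test}
Let $\rho$ be any modulus. Pathwise uniqueness holds for all coefficients satisfying \eqref{growth}--\eqref{drift} if and only if $I(\rho)=\infty$.
\end{corollary}

\begin{corollary}\label{cor:strong}
Under the hypotheses of Theorem~\ref{thm:unique}, suppose also that $b(t,x,\cdot)$ is continuous. Then for each $X_0\in C_{tem}$ there is a solution adapted to the filtration of $W$, and the law of $(X,W)$ is unique.
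\end{corollary}

\begin{remark}\rm
(a) For white noise, a modulus equal to $r^{3/4}(\log\frac1r)^\beta$ near $0$ forces uniqueness exactly when $\beta\le1/4$. Theorem~\ref{thm:unique} contains the uniqueness theorems of \cite{MP} and \cite{LXY}. It also removes their restriction on the growth of $L_K$ and weakens their Lipschitz condition on $b$.

(b) For Riesz noise, $r^\gamma$ forces uniqueness exactly when $\gamma\ge\frac12+\frac\alpha4$. Thus the exponent in \cite{RS} is sharp in every dimension, and uniqueness holds at it. Formally setting $\alpha=0$ in \eqref{test} gives the Yamada--Watanabe integral.

(c) Concavity is only a normalization, since the minimal modulus of continuity of a function on an interval is within a factor of $2$ of a concave one. We assume no regular variation of $\rho$.

(d) The test concerns a class of coefficients and signed solutions. When $I(\rho)<\infty$ it does not decide uniqueness for a given $\sigma$, or among nonnegative solutions. See \cite{Han} for uniqueness in law when $\sigma$ is bounded away from $0$, and \cite{LS} for pathwise nonuniqueness for super-Brownian motion. For Volterra equations, \cite{Hub} gives an integral condition on the kernel which implies nonuniqueness.
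\end{remark}

Here is a heuristic explanation of \eqref{test}. Let $u$ be the difference of two solutions. Where $|u|\approx a$, the noise changes $u$ by about $\delta^{1/q}\rho(a)$ in time $\delta$. It therefore needs time $\delta(a)=(a/\rho(a))^q$ to change the sign of $u$, and it creates $L^1$ mass at rate at most $a/\delta(a)$ there. Mass created from nothing must pass through every small height. If it is created at rate $\eta>0$, then $|u|\approx a$ on a fraction at least of order $\eta\,\delta(a)/a$ of space-time. These fractions are summable over dyadic $a$, which says that $I(\rho)<\infty$. Conversely, if $I(\rho)<\infty$ and $\eta$ is small, most of space-time is empty, and positive and negative mass have room to avoid each other.

Both proofs start from earlier ideas. From \cite{LXY} we take the comparison of $u$, over short time intervals, with a linear equation having a truncated multiplier. There the error $Y$ is charged through $E|Y|$. The new point is Lemma~\ref{lem:step}, which charges only $EY^2/a$, and this makes the errors summable over heights. From \cite{MMP} (see also \cite{BMP}) we take the construction of a signed solution from two populations with immigration and mutual annihilation. We do not follow individual clusters. Instead, a stopping argument on dyadic cubes shows that annihilation is of second order in the immigration rate.

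Section~\ref{sec:main} reduces the theorems to Propositions~\ref{prop:kato} and \ref{prop:kill}. Section~\ref{sec:conv} collects moment bounds used for both. The first proposition is proved in Section~\ref{sec:kato}, and the second in Sections~\ref{sec:sub} and \ref{sec:kill}.

\medskip
\noindent{\bf Convention on Constants.} The letter $C$ stands for a finite constant which need not be the same at each occurrence. In the estimates of Sections~\ref{sec:conv} and \ref{sec:sub} it depends only on $d$ and $k$, unless a subscript shows otherwise.

\section{Proof of Theorems \ref{thm:unique} and \ref{thm:nonunique}}\label{sec:main}

{\bf Notation.} Write $\la f,g\ra=\int fg\,dx$, $u_t=u(t,\cdot)$, $\sgn0=0$, and
\[
\psi(x)=\exp\bigl(-\sqrt{1+|x|^2}\bigr),\qquad \cI(D)(t,x)=\int_0^t\!\!\int p_{t-s}(x-y)D(s,y)W(ds,dy).
\]
For $\phi=\psi$ or $\psi^2$ we have $|\nabla\phi|+|\Delta\phi|\le C\phi$, and $P_t\phi\le C\phi$ for $t\le2$.

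\medskip
We shall consider fields satisfying
\begin{equation}\label{lin}
u(t,x)=P_tu_0(x)+\int_0^tP_{t-s}B_s(x)\,ds+\cI(D)(t,x)
\end{equation}
with predictable $B$ and $D$. We use three standard consequences of the stochastic Fubini theorem (see Theorem 2.6 of \cite{Wal} and Theorem 2.1 of \cite{Shi}). First, \eqref{lin} may be restarted at a deterministic time. Second, it is equivalent to its weak form, in which $\psi$ and $\psi^2$ may be used as test functions for $C_{tem}$-valued solutions. Third, for a stopping time $\tau$, the field $u^\tau_t=P_{t-t\wedge\tau}u_{t\wedge\tau}$ satisfies \eqref{lin} with $B1_{[0,\tau]}$ and $D1_{[0,\tau]}$ in place of $B$ and $D$.

The first key result says that $|u|$ gains no mass from a local time at zero.

\begin{proposition}\label{prop:kato}
Let $I(\rho)=\infty$. Let $u$ be continuous and adapted and satisfy \eqref{lin} on $[0,T]$, with $|u|+|B|+|D|\le Ke^{|x|}$ for a constant $K$. Suppose that for each $R$ there is a constant $L$ such that $|D|\le L\rho(|u|)$ for $|x|\le R$. Then, as distributions on $(0,T)\times\R^d$,
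\[
\bigl(\partial_t-\tfrac12\Delta\bigr)E|u|\le E\bigl[\sgn(u)B+|B|1(u=0)\bigr].
\]
\end{proposition}

\paragraph{Proof of Theorem \ref{thm:unique}.}
For $K$ large let
\begin{equation}\label{TK}
T_K=\inf\{t:\sup_xe^{-|x|}(|X^1(t,x)|\vee|X^2(t,x)|)>K\}\wedge K,
\end{equation}
and put $u=(X^1-X^2)^{T_K}$. By \eqref{growth} and \eqref{modulus}, Proposition~\ref{prop:kato} applies to $u$ on $[0,K]$. Moreover $B=0$ on $\{u=0\}$. Let $f=Eu^+=\frac12(E|u|+Eu)$. Since $(\partial_t-\frac12\Delta)Eu=EB$, condition \eqref{drift} and Jensen's inequality give
\[
\bigl(\partial_t-\tfrac12\Delta\bigr)f\le E[B1(u>0)]\le c_K\varpi(f).
\]
The function $f$ is continuous, $f\le Ce^{|x|}$, and $f_0=0$. We may therefore test against $\psi^2$. The bounded function $F(t)=\la f_t,\psi^2\ra/\la1,\psi^2\ra$ satisfies
\[
F(t)\le C\int_0^t\bigl(F(s)+\varpi(F(s))\bigr)ds\le C\int_0^t\varpi(F(s))\,ds .
\]
Osgood's lemma gives $F=0$. Hence $X^1\le X^2$ up to time $T_K$, and $T_K\uparrow\infty$ a.s.\qed

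Existence statements will come from the usual compactness argument, in the following form.

\begin{lemma}\label{lem:compact}
Let $Z^m$ be continuous $\R^l$-valued fields satisfying \eqref{lin} with data $(B^m,D^m)$ and a fixed initial function in $C_{tem}^l$. Assume that for all $T,\lambda>0$ and $\nu\ge2$,
\[
\sup_m\ \sup_{t\le T,\,x}e^{-\lambda|x|}E\bigl(|B^m(t,x)|^\nu+|D^m(t,x)|^\nu\bigr)<\infty .
\]
Let $b,\sigma$ be $\R^l$-valued Borel functions which are continuous in the last variable and satisfy \eqref{growth}. Assume that $E|B^m-b(\cdot,Z^m)|+E|D^m-\sigma(\cdot,Z^m)|\to0$ in $L^1_{loc}(dt\,dx)$. Then a subsequence of $Z^m$ converges in law in $C(\R_+,C_{tem})^l$ to a stochastically weak solution of the system with coefficients $b,\sigma$.
\end{lemma}

\paragraph{Proof.}
This is the argument of Section 6 of \cite{Shi} and the Appendix of \cite{MPS}. The moment bound and Burkholder's inequality give uniform weighted H\"older bounds in $L^\nu$ for the two integrals in \eqref{lin}. Kolmogorov's criterion then gives tightness. Regard the noise as a sequence of Brownian motions, and take a Skorohod representation of a joint limit $(Z,W)$. Future increments of $W$ remain independent of the past of $(Z,W)$.

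For a test function in $C_c^\infty$, the weak equation with coefficients $b(\cdot,Z^m)$ and $\sigma(\cdot,Z^m)$ holds up to an error tending to $0$ in $L^2$. By continuity and uniform integrability these coefficients converge to $b(\cdot,Z)$ and $\sigma(\cdot,Z)$ in $L^2(dP\,dt\,dx)$ on bounded sets. As $k$ is locally finite, the stochastic integrals converge as well.\qed

\paragraph{Proof of Corollary \ref{cor:strong}.}
Truncate and mollify $b$ and $\sigma$ in $X$. The resulting Lipschitz equations satisfy \eqref{growth} uniformly, so Burkholder's and Gronwall's inequalities give the moment bound of Lemma~\ref{lem:compact}. That lemma yields a stochastically weak solution. Weak existence and pathwise uniqueness imply strong existence and joint uniqueness in law by Theorem 3.14 of \cite{Kur}.\qed

We turn to Theorem~\ref{thm:nonunique}. Fix $\chi\in C_c(\R^d)$ with $0\le\chi\le1$ and $\chi\not\equiv0$. For $\eta\in(0,1]$ and $n\ge1$ consider
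\begin{equation}\label{system}
\begin{aligned}
\partial_tU&=\tfrac12\Delta U+\eta\chi-\kappa+\rho(U)\dot W,\\
\partial_tV&=\tfrac12\Delta V+\eta\chi-\kappa-\rho(V)\dot W,
\end{aligned}
\qquad\kappa=n(U\wedge V),\qquad U_0=V_0=0.
\end{equation}
The opposite signs of the noise make the two populations negatively correlated.

\begin{lemma}\label{lem:system}
For any modulus $\rho$, the system \eqref{system} has a stochastically weak solution with $U,V\ge0$. For all $T$ and $\nu\ge2$, the quantity $\sup_{t\le T,x}E(U(t,x)^\nu+V(t,x)^\nu)$ is bounded uniformly in $n$ and $\eta$.
\end{lemma}

\paragraph{Proof.}
Replace $\rho(r)$ by $\rho_m(r)=\rho(r^+)\wedge mr^+$, and $\kappa$ by $n(U^+\wedge V^+)$. This Lipschitz system has a solution by Picard iteration, with moments bounded in $x$ and locally bounded in $t$.

Define $T_K$ by \eqref{TK} for the pair $(U,V)$, and apply Proposition~\ref{prop:kato} to $u=U^{T_K}$ with the modulus $r\mapsto r$. The drift $B$ is nonnegative on $\{u\le0\}$, so $\sgn(u)B+|B|1(u=0)\le B$. Hence $(\partial_t-\frac12\Delta)Eu^-\le0$, and testing against $\psi^2$ gives $u^-=0$. Thus $U\ge0$, and likewise $V\ge0$.

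Now $0\le U\le t+\cI(\rho_m(U))$ and $\rho_m(U)\le\rho(1)(1+U)$. By Burkholder's inequality (see \eqref{bdg} and \eqref{TS}), $N(t)=\sup_x(EU(t,x)^\nu)^{2/\nu}$ satisfies
\[
N(t)\le2t^2+C\int_0^t(t-s)^{-\alpha/2}(1+N(s))\,ds,
\]
with $C$ independent of $m,n,\eta$. The same holds for $V$. Gronwall's lemma gives uniform moment bounds. Let $m\to\infty$, using Lemma~\ref{lem:compact} and Fatou's lemma.\qed

The second key result bounds the annihilated mass, however large $n$ is.

\begin{proposition}\label{prop:kill}
Let $I(\rho)<\infty$. There is a $C$, independent of $n$ and $\eta$, such that the solutions in Lemma~\ref{lem:system} satisfy
\[
E\int_0^1\la\kappa_t,\psi\ra\,dt\le C\eta^2 .
\]
\end{proposition}

\paragraph{Proof of Theorem \ref{thm:nonunique}.}
The weak form of \eqref{system} gives
\begin{equation}\label{balance}
E\la U_t,\psi\ra+E\int_0^t\la\kappa_s,\psi\ra ds=\eta t\la\chi,\psi\ra+E\int_0^t\la U_s,\tfrac12\Delta\psi\ra ds .
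\end{equation}
By Lemma~\ref{lem:system} the right side is bounded uniformly in $n$. So for each $T$,
\begin{equation}\label{overlap}
E\int_0^T\la U_t\wedge V_t,\psi\ra dt\le C_T/n .
\end{equation}
Next integrate \eqref{balance} over $t\in[0,1]$ and use Proposition~\ref{prop:kill}. This gives
\[
C\,E\int_0^1\la U_t,\psi\ra dt\ge\tfrac12\eta\la\chi,\psi\ra-C\eta^2 .
\]
Fix $\eta$ so small that the right side is positive, and put $X^n=U-V$. Since $|X^n|\ge U-U\wedge V$,
\begin{equation}\label{nontrivial}
\liminf_{n\to\infty}E\int_0^1\la|X^n_t|,\psi\ra dt>0 .
\end{equation}

The field $X^n$ satisfies \eqref{lin} with $B=0$ and $D=\rho(U)+\rho(V)$. By subadditivity,
\[
0\le D-\rho(|X^n|)\le2\rho(U\wedge V).
\]
In view of \eqref{overlap}, Lemma~\ref{lem:compact} shows that a subsequence of $X^n$ converges in law to a solution $X$ of \eqref{example}. The uniform moment bounds carry \eqref{nontrivial} to the limit, so $P(X\not\equiv0)>0$. Finally $E|X^n(t,x)|\le2\int_0^tP_s\chi(x)ds$, and the same bound holds for $X$.\qed

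\section{Some Moment Bounds for Stochastic Convolutions}\label{sec:conv}

Let $\la f,g\ra_{\cH}=\iint f(y)g(y')k(y-y')\,dy\,dy'$, which is $\la f,g\ra$ for white noise. The martingale $\int_0^t\!\int g\,dW$ has square function $\int_0^t\|g_s\|_{\cH}^2ds$. For $v\ge0$ define
\[
\cT v(t,x)=\Bigl(\int_0^t\|p_{t-s}(x-\cdot)v_s\|_{\cH}^2\,ds\Bigr)^{1/2},\qquad
\cS v(t,x)=\int_0^t(t-s)^{-\alpha/2}P_{t-s}v_s(x)\,ds .
\]
The operator $\cT$ is homogeneous and subadditive, and it is monotone because $k\ge0$. We write $Pf$ for the function $(t,x)\mapsto P_tf(x)$. Note that $1-\alpha/2=2/q$.

Put $[Z]_\nu=E(|Z|^\nu\mid\cF_0)^{1/\nu}$, taking jointly measurable versions when $Z$ is a field. The inequalities of Burkholder, Minkowski and H\"older give, for $\nu\ge2$,
\begin{equation}\label{bdg}
[\cI(D)]_\nu\le C_\nu\cT([D]_\nu),\qquad\hbox{with }C_2=1 .
\end{equation}

\begin{lemma}\label{lem:kernel}
For $v,f\ge0$ the following hold on $[0,\delta]\times\R^d$:
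\begin{align}
&(\cT v)^2\le C\cS(v^2),\qquad\cS\cS v\le C\delta^{2/q}\cS v,\label{TS}\\
&\cT(Pf)\le C\delta^{1/q}Pf.\label{TP}
\end{align}
\end{lemma}

\paragraph{Proof.}
By scaling, $k*p_r\le Cr^{-\alpha/2}$. The inequality $2g(y)g(y')\le g(y)^2+g(y')^2$ then gives
\begin{equation}\label{schur}
\|p_r(x-\cdot)g\|_{\cH}^2\le Cr^{-\alpha/2}P_r(g^2)(x).
\end{equation}
This proves the first bound in \eqref{TS}. The second follows from the semigroup property and
\[
\int_r^t(t-s)^{-\alpha/2}(s-r)^{-\alpha/2}ds=C(t-r)^{2/q}(t-r)^{-\alpha/2}.
\]
For \eqref{TP} we use, as in \cite{CD}, the identity
\[
p_{t-s}(x-y)p_s(y-z)=p_t(x-z)\,p_{s(t-s)/t}\bigl(y-z-\tfrac st(x-z)\bigr).
\]
Minkowski's inequality and \eqref{schur} with $g=1$ yield
\[
\|p_{t-s}(x-\cdot)P_sf\|_{\cH}\le C\bigl(s(t-s)/t\bigr)^{-\alpha/4}P_tf(x).
\]
Square this and integrate in $s$.\qed

We now fix $\ve_0\in(0,1]$, depending only on $d$ and $k$, small enough for the next two proofs. In both lemmas the time interval is $[0,\delta]$, where
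\begin{equation}\label{short}
\delta\le1\quad\hbox{and}\quad\lambda\delta^{1/q}\le\ve_0 .
\end{equation}

\begin{lemma}\label{lem:second}
Assume \eqref{short}. Let $Y,G,D$ be predictable with $\sup_{t,x}e^{-2|x|}E(Y^2+G^2)<\infty$, and let $f\ge0$ be an $\cF_0$-measurable field. Suppose that $|D|\le\lambda|Y|+|G|$, and that $|Y|\le Pf+|\cI(D)|$ a.s.\ at each $(t,x)$. Then
\[
EY^2\le C\,E(Pf)^2+C\cS(EG^2).
\]
\end{lemma}

\paragraph{Proof.}
Let $v=[Y]_2$ and $g=[G]_2$. By \eqref{bdg}, $v\le Pf+\cT g+\lambda\cT v$. Iterating,
\[
v\le\sum_{i<N}(\lambda\cT)^iPf+\sum_{i<N}(\lambda\cT)^i\cT g+(\lambda\cT)^Nv .
\]
By Lemma~\ref{lem:kernel},
\[
(\lambda\cT)^iPf\le(C\ve_0)^iPf,\qquad(\lambda\cT)^i\cT g\le C(C\ve_0)^i\cS(g^2)^{1/2}.
\]
In the same way $(\lambda\cT)^Nv\le C\lambda(C\ve_0)^{N-1}\cS(v^2)^{1/2}$. If $C\ve_0\le1/2$ this tends to $0$ a.s., because $\cS(v^2)$ has finite mean. Hence $v\le2Pf+C\cS(g^2)^{1/2}$. Square and take expectations.\qed

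Positivity for linear equations is well known; see \cite{Shi} and Proposition 2.1 of \cite{LXY} for white noise. We include a short proof which covers both of our cases.

\begin{lemma}\label{lem:linear}
Assume \eqref{short}. Let $\xi$ be predictable with $|\xi|\le\lambda$, and let $f$ be $\cF_0$-measurable with $0\le f\le Ke^{|x|}$ for a constant $K$. Then $v=Pf+\cI(\xi v)$ has a predictable solution with $\sup_{t,x}e^{-\nu|x|}E|v|^\nu<\infty$ for all $\nu\ge2$. At each $(t,x)$, a.s.,
\[
v\ge0\quad\hbox{and}\quad E\bigl(|v-Pf|\bigm|\cF_0\bigr)\le\tfrac14Pf .
\]
\end{lemma}

\paragraph{Proof.}
By \eqref{bdg} and \eqref{TS}, the map $v\mapsto\cI(\xi v)$ is a contraction in each of these weighted norms on short time intervals. This gives existence and uniqueness. On such an interval $[0,h]$ we have $v=\sum_iv^{(i)}$, where $v^{(0)}=Pf$ and $v^{(i+1)}=\cI(\xi v^{(i)})$. By \eqref{bdg} and \eqref{TP},
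\[
[v^{(i)}]_\nu\le(C_\nu\lambda h^{1/q})^iP|f| .
\]
Taking $\nu=2$ and $h=\delta$ proves the last assertion, if $\ve_0$ is small.

For positivity fix $\nu>q$ and restart the series at a time $r$. Put
\[
m=P_hv_r(x),\qquad\bar m=P_h|v_r|(x),\qquad Z=v(r+h,x)-m .
\]
For small $h$ we obtain $E(Z\mid\cF_r)=0$ and $E(|Z|^\nu\mid\cF_r)\le(\ve\bar m)^\nu$, where $\ve=2C_\nu\lambda h^{1/q}\le\frac12$. We claim that
\[
E(|m+Z|\mid\cF_r)\le(1+(2\ve)^\nu)\,\bar m .
\]
If $|m|\le\bar m/2$, this follows from the triangle inequality. Otherwise it follows from
\[
|m+Z|\le|m|+\sgn(m)Z+2|Z|1(|Z|>\bar m/2).
\]
Iterating the claim with $h=t/N$ gives
\[
E|v(t,x)|\le\bigl(1+O(N^{-\nu/q})\bigr)^NP_t(Ef)(x).
\]
As $N\to\infty$ the right side tends to $P_t(Ef)(x)=Ev(t,x)$. Thus $v(t,x)\ge0$ a.s.\qed

\section{Proof of Proposition \ref{prop:kato}}\label{sec:kato}

We first estimate the mass created in one time step.

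\begin{lemma}\label{lem:step}
Assume \eqref{short}. Let $u$ satisfy \eqref{lin} on $[0,\delta]$, with $u_0$ being $\cF_0$-measurable and $|u|+|B|+|D|\le Ke^{|x|}$. Suppose that $D=\xi u+G$, where $\xi$ is predictable and $|\xi|\le\lambda$. Put $J(t,x)=\int_0^tP_{t-s}B_s(x)ds$. Let $\varsigma=1$ if $P_\delta u_0(x)\ge0$, and $\varsigma=-1$ otherwise. Then for every $a>0$, at the point $(\delta,x)$,
\[
E|u|\le P_\delta(E|u_0|)+E(\varsigma J)+2E\bigl(|u|;|u|\le a\bigr)+\frac{C}{a}\Bigl(\cS(EG^2)+K^2\delta^2e^{2|x|}\Bigr),
\]
where $C$ depends only on $d$ and $k$.
\end{lemma}

\paragraph{Proof.}
Let $v_1$ and $v_2$ be given by Lemma~\ref{lem:linear} with $f=u_0^+$ and $f=u_0^-$ respectively. Then $Y=u-v_1+v_2$ satisfies $Y=J+\cI(\xi Y+G)$. We have $|J|\le CK\delta e^{|x|}$ and $e^{|x|}\le P_t(e^{|\cdot|})(x)\le Ce^{|x|}$. So Lemma~\ref{lem:second} gives
\begin{equation}\label{Ybound}
EY^2\le C\bigl(\cS(EG^2)+K^2\delta^2e^{2|x|}\bigr).
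\end{equation}

From now on all fields are evaluated at $(\delta,x)$, and $E_0$ denotes conditional expectation given $\cF_0$. Let $m_1=P_\delta u_0^+(x)$ and $m_2=P_\delta u_0^-(x)$. We work on the $\cF_0$-measurable event $\{\varsigma=1\}=\{m_1\ge m_2\}$. First,
\begin{equation}\label{negpart}
u^-\le|u|1(|u|\le a)+4Y^2/a+2(v_2-v_1)^+ .
\end{equation}
To see this, suppose $u^->a$. If $|Y|\ge u^-/2$, then $u^-\le(u^-)^2/a\le4Y^2/a$. If $|Y|<u^-/2$, then $v_2-v_1=u^-+Y\ge u^-/2$.

Next let $c=m_2/m_1\in[0,1]$, with $0/0=0$. Since $v_1\ge0$ and $cm_1=m_2$,
\[
(v_2-v_1)^+\le(v_2-cv_1)^+\le|v_2-m_2|+c|v_1-m_1| .
\]
Lemma~\ref{lem:linear} therefore gives $E_0(v_2-v_1)^+\le m_2/2$. Now $|u|=u+2u^-$ and $E_0u=m_1-m_2+E_0J$. Together with \eqref{negpart} these give
\[
E_0|u|\le m_1+m_2+E_0(\varsigma J)+2E_0\bigl(|u|;|u|\le a\bigr)+8E_0Y^2/a .
\]
On $\{\varsigma=-1\}$ the same bound follows by considering $-u$. Take expectations and use \eqref{Ybound}.\qed

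\paragraph{Proof of Proposition \ref{prop:kato}.}
Fix a nonnegative $\phi\in C_c^\infty((0,T)\times\R^d)$ supported in $\{|x|\le R\}$. Choose $L>0$ so that $|D|\le L\rho(|u|)$ for $|x|\le R+1$. Constants below may depend on all of these data, but not on $j$.

{\it Step 1: heights and time steps.} Let $a_0=1$, and for $j\ge1$ define $a_j$ by $\rho(a_j)=2^{-j}\rho(1)$. Concavity gives $a_{j+1}\le a_j/2$. Put $\lambda_j=L\rho(a_j)/a_j$. Splitting $I(\rho)$ at the points $a_j$ shows that
\[
\infty=I(\rho)\le C\sum_j\frac{a_j^{q-1}}{\rho(a_j)^q}=C\sum_j\frac{\lambda_j^{-q}}{a_j}.
\]
Any divergent positive series dominates a divergent positive series whose terms tend to $0$. We may therefore choose $\delta_j>0$ so that $(\lambda_j,\delta_j)$ satisfies \eqref{short} and $w_j=\delta_j/a_j$ satisfies
\[
w_j\to0,\qquad\sum_jw_j=\infty .
\]

Let
\[
g_j(r)=\frac{\rho(r)}{\rho(a_j)}1(r\le a_j),\qquad\Gamma_j=\int_0^T\!\!\int_{|x|\le R+1}Eg_j(|u|)\,dx\,dt .
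\]
Summing a geometric series gives $\sum_jg_j\le2$. Thus $\sum_j\Gamma_j<\infty$, and so
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\Gamma_j/w_j=0 .
\end{equation}

{\it Step 2: the error at height $a_j$.} Let $\xi=D/u$ on $\{|u|>a_j,\ |x|\le R+1\}$ and $\xi=0$ elsewhere. Let $G=D-\xi u$. Since $\rho(r)/r$ is nonincreasing, $|\xi|\le\lambda_j$ and
\[
|u|1(|u|\le a_j)\le a_jg_j(|u|).
\]
Since $g_j^2\le g_j$, we also have
\[
G^2\le\lambda_j^2a_j^2g_j(|u|)1(|x|\le R+1)+K^2e^{2|x|}1(|x|>R+1).
\]
Apply Lemma~\ref{lem:step} on $[t-\delta_j,t]$ with $a=a_j$, and write $\varsigma_j(t,x)$ and $J_j(t,x)$ for the corresponding sign and drift integral. Multiply by $\phi(t,x)/\delta_j$ and integrate.

The first part of the bound on $G^2$ contributes at most
\[
\frac{C}{a_j\delta_j}\,\delta_j^{2/q}\lambda_j^2a_j^2\,\Gamma_j\le\frac{C\Gamma_j}{w_j}.
\]
The term $E(|u|;|u|\le a_j)$ also contributes at most $C\Gamma_j/w_j$. For $|x|\le R$, the second part of the bound on $G^2$ adds at most $C\delta_j^2$ to $\cS(EG^2)$, by the Gaussian tail. This and the last term in Lemma~\ref{lem:step} contribute at most $Cw_j$. With $f=E|u|$ we obtain, for large $j$,
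\begin{equation}\label{discrete}
\iint\phi\,\frac{f_t-P_{\delta_j}f_{t-\delta_j}}{\delta_j}\,dx\,dt\le\iint\phi\,E\Bigl(\varsigma_j\frac{J_j}{\delta_j}\Bigr)dx\,dt+C\Bigl(\frac{\Gamma_j}{w_j}+w_j\Bigr).
\end{equation}

{\it Step 3: the limit.} After moving $P_{\delta_j}$ and the time shift onto $\phi$, dominated convergence shows that the left side of \eqref{discrete} tends to $-\iint f\,(\partial_t+\frac12\Delta)\phi$. The field $J_j/\delta_j$ is the convolution of $B$ with a space-time approximate identity, so it tends to $B$ in $L^1(\phi\,dx\,dt\,dP)$. By continuity of $u$, we have $\varsigma_j\to\sgn(u)$ on $\{u\ne0\}$. Hence the first term on the right has upper limit at most
\[
\iint\phi\,E\bigl[\sgn(u)B+|B|1(u=0)\bigr]dx\,dt .
\]
Let $j\to\infty$ along a subsequence realizing \eqref{liminf}.\qed

This completes the proof of Theorem~\ref{thm:unique}.

\section{Local Bounds on Nonnegative Subsolutions}\label{sec:sub}

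This section shows that, under a sublinear noise coefficient, only a small part of the expected mass is carried by paths on which the local mass stays small. The estimates are stated at unit scale and will be applied to rescalings of \eqref{system}.

Let $\eta>0$, and let $\varrho$ be a modulus such that
\begin{equation}\label{sublinear}
\varrho(r)\ge\lambda r\quad\hbox{whenever }\lambda\ge1\hbox{ and }r\le\tfrac18\lambda^{-3q/2}.
\end{equation}
No constant in this section depends on $\eta$ or $\varrho$.

\medskip
\noindent{\bf Definition.} A {\it subsolution} for $(\eta,\varrho,W)$ is a nonnegative adapted field $U$, with paths in $C([0,2],C_{tem})$ and $\sup_{t,x}EU(t,x)^2<\infty$, which has the following two properties.
\begin{itemize}
\item[(S1)] For $\phi\in\{\psi,\psi^2\}$ and $M_t(\phi)=\int_0^t\!\int\phi\,\varrho(U)\,dW$, the process
\[
\la U_t,\phi\ra-\int_0^t\bigl(\la U_s,\tfrac12\Delta\phi\ra+\eta\la1,\phi\ra\bigr)ds-M_t(\phi)
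\]
is nonincreasing.
\item[(S2)] For $r<t$ and $x\in\R^d$, a.s.,
\[
U(t,x)\le P_{t-r}U_r(x)+\eta(t-r)+\int_r^t\!\!\int p_{t-s}(x-y)\varrho(U(s,y))W(ds,dy).
\]
\end{itemize}

A subsolution remains one after conditioning on an event in $\cF_0$. Put
\[
A_t=\la U_t,\psi\ra+\eta,\qquad\hat A_t=\la U_t,\psi^2\ra+\eta\le A_t .
\]
By (S1) there is a $c_0=c_0(d)$ such that
\begin{equation}\label{super}
dA\le c_0A\,dt+dM(\psi),\qquad d\hat A\le c_0\hat A\,dt+dM(\psi^2).
\end{equation}
In particular $e^{-c_0t}A_t$ and $e^{-c_0t}\hat A_t$ are continuous supermartingales. Set
\[
\zeta=\bigl(1+q(d+3)/2\bigr)^{-1}.
\]

\begin{proposition}\label{prop:contract}
Let $U$ be a subsolution, $\theta\in(0,1]$ and $s_*\in[\frac34,\frac32]$. Then
\[
E\Bigl(\hat A_{s_*};\ \sup_{s\le s_*}A_s<\theta\Bigr)\le C\bigl(\theta^\zeta EA_0+\eta\bigr).
\]
\end{proposition}

\paragraph{Proof.}
Let $\tau_m=\inf\{s:A_s\ge m\}\wedge2$ and $\pi_m=P(\tau_m<\tau_{2m})$. The maximal inequality gives $\pi_m\le CEA_0/m$. We shall show that
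\begin{equation}\label{stage}
E\int_{\tau_m}^{\tau_{2m}}\la U_s,\psi^2\ra ds\le Cm^{1+\zeta}\pi_m\qquad\hbox{for }m\le1 .
\end{equation}
Assume this for the moment. Since $\tau_m=0$ for $m\le\eta$, summing over $m=2^{-i}\theta$, $i\ge1$, gives
\[
E\int_0^{\tau_\theta}\hat A_s\,ds\le C\theta^\zeta EA_0+2\eta .
\]
For $s<3/4$, the event in the proposition is contained in $\{s<\tau_\theta\}\in\cF_s$. By the supermartingale property the expectation to be estimated is at most $CE(\hat A_s;s<\tau_\theta)$. Averaging over $s\in[0,3/4)$ gives the result.

It remains to prove \eqref{stage}. We may assume $\eta<2m$, since otherwise $\tau_{2m}=0$. On $\{\tau_m<\tau_{2m}\}$ we have $A\le2m$ throughout $[\tau_m,\tau_{2m}]$.

{\it Step 1: a bound on the noise.} Apply It\^o's formula to $(2m-A)^2$ on this interval and use \eqref{super}. This gives
\[
E\int_{\tau_m}^{\tau_{2m}}\|\psi\varrho(U_s)\|_{\cH}^2\,ds\le Cm^2\pi_m .
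\]
For $g\ge0$ we have $\la g,\psi^2\ra\le C\|g\psi\|_{\cH}$. For white noise this is the Cauchy--Schwarz inequality. For Riesz noise it follows from $\psi(y)\psi(y')\le Ck(y-y')$. By Cauchy--Schwarz in $(s,\omega)$,
\begin{equation}\label{noise}
E\int_{\tau_m}^{\tau_{2m}}\la\varrho(U_s),\psi^2\ra ds\le Cm\pi_m .
\end{equation}

{\it Step 2: low values.} Let $\lambda=m^{-\zeta}\ge1$ and $h=\sup\{r:\varrho(r)\ge\lambda r\}$. By \eqref{sublinear}, $h\ge\lambda^{-3q/2}/8$. Since $U1(U\le h)\le\varrho(U)/\lambda$, the bound \eqref{noise} shows that $\{U\le h\}$ contributes at most $Cm\pi_m/\lambda=Cm^{1+\zeta}\pi_m$ to \eqref{stage}. If $h=\infty$ we are done.

{\it Step 3: high values.} Suppose $h<\infty$, so that $\varrho(h)=\lambda h$. Then
\[
\varrho(U)\le\lambda U+g,\quad\hbox{where }g=\varrho(U)1(U\le h)\hbox{ satisfies }g^2\le\lambda h\varrho(U).
\]
Let $\delta=(\ve_0/\lambda)^q\le1/\lambda$. The times in $[\tau_m,\tau_m+\delta]$ contribute at most $2m\pi_m/\lambda$ to \eqref{stage}.

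For later times, fix $r\in[0,2-\delta]$ and put $e_s=1(\tau_m\le r<\tau_{2m},\ s\le\tau_{2m})$ for $s\ge r$. By (S2) and the local property of stochastic integrals, Lemma~\ref{lem:second} applies on $[r,r+\delta]$ with
\[
Y=eU,\qquad D=e\varrho(U),\qquad G=eg,\qquad f=e_r(U_r+\eta).
\]
Integrating its conclusion against $\psi^2$ gives
\begin{align*}
E\bigl(e_{r+\delta}\la U_{r+\delta}^2,\psi^2\ra\bigr)\le{}&CE\bigl(e_r\la(P_\delta U_r+\eta)^2,\psi^2\ra\bigr)\\
&+C\lambda h\int_r^{r+\delta}(r+\delta-s)^{-\alpha/2}E\bigl(\la\varrho(U_s),\psi^2\ra;\tau_m\le s\le\tau_{2m}\bigr)ds .
\end{align*}
We have $\psi(x)p_\delta(x-y)\le C\delta^{-d/2}\psi(y)$, and hence $\psi P_\delta U_r\le C\delta^{-d/2}A_r$. Also $\la P_\delta U_r,\psi\ra\le CA_r$. So the first term on the right is at most $C\delta^{-d/2}m^2\pi_m$.

Integrate over $r$, use \eqref{noise}, and note that $U1(U>h)\le U^2/h$. We find
\[
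E\int1(\tau_m+\delta\le t<\tau_{2m})\la U_t1(U_t>h),\psi^2\ra dt\le Cm\pi_m\Bigl(\frac{m\delta^{-d/2}}h+\lambda\delta^{2/q}\Bigr).
\]
Here $\lambda\delta^{2/q}\le1/\lambda$. By the choice of $\zeta$, we also have $m\delta^{-d/2}/h\le Cm\lambda^{q(d+3)/2}=C/\lambda$. This proves \eqref{stage}.\qed

The negative correlation in \eqref{system} gives a similar bound for a product.

\begin{corollary}\label{cor:product}
Let $U$ be a subsolution for $(\eta,\varrho,W)$ and $V$ a subsolution for $(\eta,\varrho,-W)$. Let $A',\hat A'$ be the processes associated with $V$.

\noindent(a) The process $e^{-2c_0t}A_tA'_t$ is a supermartingale.

\noindent(b) For $\theta,s_*$ as above and $\Lambda=\{\sup_{s\le s_*}A_s\vee A'_s<\theta\}$,
\[
E(\hat A_{s_*}\hat A'_{s_*};\Lambda)\le C\bigl(\theta^\zeta E(A_0A'_0)+\eta EA'_0\bigr).
\]
\end{corollary}

\paragraph{Proof.}
(a) The covariation of $A$ and $A'$ has density $-\la\psi\varrho(U),\psi\varrho(V)\ra_{\cH}\le0$. By \eqref{super} and It\^o's formula the process is a nonnegative local supermartingale with integrable initial value.

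(b) Let $g_s=\psi^2\varrho(V_s)/\hat A'_s\ge0$, and let $\mathcal E$ be the stochastic exponential of $N_t=-\int_0^t\!\int g\,dW$. It\^o's formula for $\log\hat A'$ and \eqref{super} give
\begin{equation}\label{mult}
\hat A'_t\le e^{c_0t}A'_0\,\mathcal E_t .
\end{equation}
Let $R_l=\inf\{t:\mathcal E_t\vee\la N\ra_t\ge l\}\wedge2$ and $Z=A'_01(A'_0<\theta)$. We may assume $EZ>0$, since otherwise $\Lambda$ is null. Let $Q$ be the probability with bounded density $Z\mathcal E_{R_l}/EZ$. By Girsanov's theorem,
\[
\tilde W(ds,dy)=W(ds,dy)+1(s\le R_l)\,(k*g_s)(y)\,dy\,ds
\]
is under $Q$ a noise with the same covariance as $W$.

Since $k*g_s\ge0$, the integral of a nonnegative field against $W$ equals its integral against $\tilde W$ minus a nondecreasing process. Therefore $U$ is under $Q$ a subsolution for $(\eta,\varrho,\tilde W)$. Proposition~\ref{prop:contract} gives
\[
E\bigl(Z\mathcal E_{s_*\wedge R_l}\hat A_{s_*};\Lambda\bigr)\le CE\bigl(Z(\theta^\zeta A_0+\eta)\bigr).
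\]
Let $l\to\infty$, and use Fatou's lemma and \eqref{mult}.\qed

\section{Proof of Proposition \ref{prop:kill}}\label{sec:kill}

Assume $I(\rho)<\infty$. We first attach a height $a_j$ to each time scale $4^{-j}$. The sequences $a_j$ and $w_j$ of this section are unrelated to those of Section~\ref{sec:kato}.

\begin{lemma}\label{lem:scales}
There are $w_j>0$, $j\ge0$, with $\sum_jw_j<\infty$ and $\frac12\le w_{j+1}/w_j\le2$, which have the following property. If $a_j=4^{-j}/w_j$, then each modulus
\[
\varrho_j(r)=4^{-j/q}\rho(a_jr)/a_j
\]
satisfies \eqref{sublinear}.
\end{lemma}

\paragraph{Proof.}
The function $\delta(r)=(r/\rho(r))^q$ is continuous and nondecreasing on $(0,1]$, and $I(\rho)=\int_0^1\delta(r)r^{-2}dr$. Hence $\delta(0+)=0$. Let $h_j=\max\{r\in(0,1]:\delta(r)\le4^{-j}\}$. Then
\[
\sum_j4^{-j}(h_j^{-1}-1)=\int_0^1\sum_j4^{-j}1\bigl(4^{-j}<\delta(r)\bigr)\frac{dr}{r^2}\le\frac43I(\rho)<\infty .
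\]
Put $w_j=\sum_{i\ge0}2^{-|i-j|}4^{-i}/h_i$. This sequence is summable and has the stated ratios. Moreover $a_j\le h_j$ and $\frac18\le a_{j+1}/a_j\le\frac12$.

Given $\lambda\ge1$, let $i\ge0$ be the least integer with $4^{i/q}\ge\lambda$. If $r\le\lambda^{-3q/2}/8$, then $r\le8^{-i}$, and so $a_jr\le a_{j+i}\le h_{j+i}$. Therefore $\rho(a_jr)\ge4^{(j+i)/q}a_jr$, which gives $\varrho_j(r)\ge\lambda r$.\qed

\paragraph{Proof of Proposition \ref{prop:kill}.}
Extend $W$ to times in $[-1,0]$ by an independent noise, and set $U=V=\kappa=0$ there. A {\it cube of generation $j$} is a set
\[
[t,t+4^{-j})\times\bigl(x+[0,2^{-j})^d\bigr),\qquad t\in4^{-j}\mathbb Z\cap[0,1),\quad x\in2^{-j}\mathbb Z^d .
\]
We shall assign the annihilation at each point to the first generation at which one of the two populations is large nearby.

{\it Step 1: rescaling.} Fix $z\in[0,1)\times\R^d$. Let $Q_j$ be the cube of generation $j$ containing $z$, let $(t_j,x_j)$ be its corner, and put $s_j=t_j-4^{-j}$. For $s\in[0,2]$ define
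\[
U^j(s,y)=a_j^{-1}U(s_j+4^{-j}s,\ x_j+2^{-j}y),\qquad
\kappa^j(s,y)=w_j\,\kappa(s_j+4^{-j}s,\ x_j+2^{-j}y),
\]
and define $V^j$ like $U^j$. Under this change of variables the covariance of $\dot W$ is multiplied by $4^{j(1+\alpha/2)}$. Hence $(U^j,V^j)$ solves a system of the form \eqref{system}, driven by a noise $W^j$ with the same covariance as $W$. Its noise coefficient is $\varrho_j$, its annihilation density is $\kappa^j$, and its immigration rate is at most
\[
\eta_j=\eta w_j .
\]
Thus $U^j$ and $V^j$ are subsolutions for $(\eta_j,\varrho_j,W^j)$ and $(\eta_j,\varrho_j,-W^j)$, in the filtration $\cF^j_s=\cF_{s_j+4^{-j}s}$. Let $A^j,\hat A^j$ and $A'^j,\hat A'^j$ be the associated processes.

In these coordinates the time $s_{j+1}$ becomes
\[
s^*_j=4^j(s_{j+1}-s_j)\in\{\tfrac34,1,\tfrac54,\tfrac32\},
\]
and $Q_{j+1}$ becomes a subset of $[s_j^*,2]\times[0,1]^d$. We have $\psi(2(y-y_0))\le C\psi(y)^2$ for $y_0\in[0,1]^d$. Since $a_j\le8a_{j+1}$ and $\eta_{j+1}\le2\eta_j$, it follows that
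\begin{equation}\label{link}
A^{j+1}_0\le C\hat A^j_{s_j^*},\qquad A'^{j+1}_0\le C\hat A'^j_{s_j^*}.
\end{equation}

{\it Step 2: moments up to the first large generation.} For $\theta\in(0,1]$ let
\[
\Lambda_j=\Bigl\{\sup_{s\le s_j^*}A^j_s\vee A'^j_s<\theta\Bigr\},\qquad\Omega_j=\bigcap_{i<j}\Lambda_i\in\cF_{s_j},
\]
with $\Omega_0$ the whole space. Put
\[
\mu_j=E(A^j_0+A'^j_0;\Omega_j),\qquad\Pi_j=E(A^j_0A'^j_0;\Omega_j).
\]
Then $\mu_0=2\eta_0$ and $\Pi_0=\eta_0^2$. Apply Proposition~\ref{prop:contract} and Corollary~\ref{cor:product}(b) conditionally on $\Omega_j$. With \eqref{link} they give
\[
\mu_{j+1}\le C_1(\theta^\zeta\mu_j+\eta_j),\qquad\Pi_{j+1}\le C_1(\theta^\zeta\Pi_j+\eta_j\mu_j),
\]
where $C_1$ depends only on $d$ and $k$. Fix $\theta$ so that $C_1\theta^\zeta\le1/8$. Since $\eta_j\le2\eta_{j+1}$,
\[
\frac{\mu_{j+1}}{\eta_{j+1}}\le\frac14\,\frac{\mu_j}{\eta_j}+2C_1,\qquad
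\frac{\Pi_{j+1}}{\eta_{j+1}^2}\le\frac12\,\frac{\Pi_j}{\eta_j^2}+4C_1\frac{\mu_j}{\eta_j}.
\]
Both ratios are therefore bounded. In particular,
\begin{equation}\label{Pi}
\Pi_j\le C\eta^2w_j^2 .
\end{equation}

{\it Step 3: annihilation in the first large generation.} Let $\tau=\inf\{s:A^j_s\vee A'^j_s\ge\theta\}\wedge2$, and let
\[
F_j=\Omega_j\setminus\Lambda_j=\Omega_j\cap\{\tau\le s_j^*\}\in\cF^j_\tau .
\]
Keeping the annihilation term in the weak equation for $U^j$ shows that
\[
e^{-c_0t}A^j_t+\int_0^te^{-c_0s}\la\kappa^j_s,\psi\ra ds
\]
is a nonnegative supermartingale. The same is true with $A'^j$ in place of $A^j$, and with the same $\kappa^j$. So the annihilation after $\tau$ is controlled by the smaller population:
\[
E\Bigl(\int_\tau^2\la\kappa^j_s,\psi\ra ds\Bigm|\cF^j_\tau\Bigr)\le C\,(A^j_\tau\wedge A'^j_\tau).
\]
On $F_j$ the larger of $A^j_\tau$ and $A'^j_\tau$ is at least $\theta$, so the smaller is at most $A^j_\tau A'^j_\tau/\theta$. By Corollary~\ref{cor:product}(a) and \eqref{Pi},
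\[
E\Bigl(\int_{s_j^*}^2\la\kappa^j_s,\psi\ra ds;F_j\Bigr)\le CE(A^j_\tau A'^j_\tau;\Omega_j)\le C\Pi_j\le C\eta^2w_j^2 .
\]
Return to the original coordinates, recalling the factor $w_j$ in the definition of $\kappa^j$. With $|Q|$ denoting the volume of $Q$, we get
\begin{equation}\label{cube}
E\Bigl(\int_{Q_{j+1}}\kappa\,dx\,dt;\ F_j\Bigr)\le C\eta^2w_j|Q_{j+1}| .
\end{equation}

{\it Step 4: summation.} We now let $z$ vary and write $F_j(z)$. This event depends on $z$ only through $Q_{j+1}$. If $\kappa(z)>0$, then $U(z)>0$. Since $U$ is continuous and $a_j\to0$, it follows that $A^j_0\to\infty$, and so some $F_j(z)$ occurs. Thus
\[
\kappa(z)\le\sum_{j\ge0}\kappa(z)1_{F_j(z)} .
\]
Let $Q$ be a cube of generation $0$. Sum \eqref{cube} over its subcubes of generation $j+1$, and then over $j$. This gives
\[
E\int_Q\kappa\,dx\,dt\le C\eta^2\sum_jw_j ,
\]
and the series converges by Lemma~\ref{lem:scales}. No constant here depends on $n$, $\eta$ or $Q$. Multiply by $\sup_{(t,x)\in Q}\psi(x)$ and sum over $Q$.\qed

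This completes the proof of Theorem~\ref{thm:nonunique}.

\end{document}
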